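# Grafting and homeomorphisms of the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dumas and Wolf proved that every point in the Teichmüller space of a closed hyperbolic surface is reached by a unique grafting of that surface. We show that existence holds for every hyperbolic surface with finitely generated fundamental group, with no quasiconformality assumption on the marking. In particular, every orientation-preserving circle homeomorphism comes from a grafting of the hyperbolic plane. Finite generation cannot be dropped, and uniqueness fails when the area is infinite. For quasisymmetric data on an arbitrary surface, we find the optimal growth exponent for the Schwarzian derivative that restores uniqueness.

## 1. Introduction

This paper asks which conformal structures can be reached by grafting a fixed hyperbolic surface, when the surface need not be compact and the marking need not be quasiconformal.

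Grafting thickens the leaves of a measured lamination $\lambda$ on a hyperbolic surface $X$ into Euclidean strips. It produces a projective surface $\mathrm{Gr}_\lambda X$, an underlying Riemann surface $\mathrm{gr}_\lambda X$, and a map $\kappa:\mathrm{gr}_\lambda X\to X$ that collapses the strips. Building on Scannell–Wolf [SW], Dumas and Wolf proved the following.

**Theorem** (Dumas–Wolf [DW, Thm. 1.1]). *If $X$ is closed, then $\lambda\mapsto \mathrm{gr}_\lambda X$ is a bitangentiable homeomorphism from the space of measured laminations to Teichmüller space.*

Schlenker [Sc] recently proved a smooth counterpart, also for closed surfaces. The parallel statement for earthquakes has much wider scope: by Thurston [Th], every orientation-preserving circle homeomorphism is the boundary value of a left earthquake with a unique measured lamination. We examine how much of this holds for grafting.

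### Results on grafting

Write $X=\mathbb H/\Gamma$, with $\mathbb H$ the hyperbolic plane in the disk model. All surfaces are oriented and all circle homeomorphisms preserve orientation. A circle homeomorphism $h$ is *compatible* with $\Gamma$ if $h\Gamma h^{-1}$ is a Möbius group. It then describes a Riemann surface $\mathbb D/h\Gamma h^{-1}$ marked by $X$, including a marking of the ideal boundary. Teichmüller space corresponds to the quasisymmetric $h$.

A measured lamination $\lambda$ on $\mathbb H$ *realizes* $h$ if $\mathrm{gr}_\lambda\mathbb H$ can be identified conformally with the unit disk $\mathbb D$ so that $\kappa$ extends continuously to $\overline{\mathbb D}$ with boundary values $h^{-1}$. We write $\Phi$ for the Schwarzian derivative of the developing map in this coordinate. The main result is:

**Theorem 1.1.** *If $\Gamma$ is finitely generated, every circle homeomorphism $h$ compatible with $\Gamma$ is realized by a $\Gamma$-invariant measured lamination. If $X$ has infinite area, there are infinitely many such laminations. If $X=\mathbb H$, then for each $h$ their Schwarzians are dense among the holomorphic functions on $\mathbb D$, for locally uniform convergence.*

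In the quasisymmetric case a growth condition selects one solution. Let $\|\lambda\|$ be the supremum, over unit disks in $\mathbb H$, of the mass of the leaves meeting the disk. Call $\lambda$ *bounded* if $\|\lambda\|<\infty$.

**Theorem 1.2.** *Let $\Gamma$ be arbitrary, and let $h$ be quasisymmetric and compatible with $\Gamma$. Exactly one lamination realizing $h$ satisfies*
$$|\Phi(z)|=O\big((1-|z|)^{-p}\big)\quad\text{for some }p<4 .$$
*It is bounded and $\Gamma$-invariant. With $p=4$, uniqueness fails even for $h=\mathrm{id}$.*

Bounded laminations correspond to $p=2$. Their dependence on $h$ can be estimated with constants independent of the surface. For an integrable holomorphic quadratic differential $\varphi$ on $\mathbb H$, put
$$\langle e(\lambda),\varphi\rangle=-\tfrac12\int\!\!\int_\ell\varphi(\ell',\ell')\,ds\,d\lambda(\ell).$$
Up to a factor $\pm i$, the functional $e(\lambda)$ is the infinitesimal earthquake along $\lambda$. Give it the dual norm, and let $d_T$ be the Teichmüller metric of universal Teichmüller space.

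**Theorem 1.3.** *For bounded $\lambda,\lambda'$,*
$$d_T(\mathrm{gr}_\lambda X,\mathrm{gr}_{\lambda'}X)\le3\|e(\lambda)-e(\lambda')\|.$$
*If both graftings are within distance $R$ of $X$, then also $\|e(\lambda)-e(\lambda')\|\le C(R)\,d_T(\mathrm{gr}_\lambda X,\mathrm{gr}_{\lambda'}X)$.*

Unlike the earthquake theorem, Theorem 1.1 does not extend to all groups.

**Theorem 1.4.** *There are a Fuchsian group $\Gamma$ and a compatible circle homeomorphism that no $\Gamma$-invariant lamination realizes.*

We do not determine which infinitely generated groups satisfy Theorem 1.1.

### Methods

For Theorem 1.1 we move boundary values by Mergelyan approximation along thin arcs, and restore the hyperbolic structure by a fixed point argument. The use of arcs resembles the exposing of boundary points in [FW]. The collapsing map is controlled by a version of Bishop's Lipschitz estimate for domes [BiC]. Harmonic extensions of circle homeomorphisms are studied in [HE].

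The fixed point argument needs the bounded case of Theorem 1.2. We deduce it from the Dumas–Wolf theorem by approximating with reflection groups, a device also used in [BDMS]. The required local estimate is a weighted form of the energy method of [SW]. The a priori bound starts from the maximal distance to a quasi-isometry, as in the work of Markovic [Ma] and Benoist–Hulin [BH] on harmonic maps. For closed surfaces, a Lipschitz bound for grafting in the other variable is due to Choi–Dumas–Rafi [CDR].

### Organization of the paper

**§2** collects background and compactness statements. **§3** shows that growth with $p<4$ forces boundedness. **§4** contains the infinitesimal estimates, which give Theorems 1.2 and 1.3 in **§5**. The main theorem is proved in **§6**, and Theorem 1.4 in **§7**.

## 2. Grafting the hyperbolic plane

### Thurston's construction

A measured lamination on $\mathbb H$ is a locally finite measure on the space of geodesics whose support consists of disjoint geodesics. Convergence is weak-$*$. We use the following facts about $Z=\mathrm{Gr}_\lambda\mathbb H$; see [KP] and [BB, Ch. 3–4].

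**(G1)** The *Thurston metric* $g$ is the infimum of the Poincaré metrics of the round disks in $Z$. It is complete and $C^{1,1}$. The map $\kappa$ is proper, onto and $1$-Lipschitz, with connected fibers. The lamination lifts to $Z$, where its transverse measure has no atoms. The area element of $g$ is $\kappa^*(\text{area})$ plus the product of leaf length and transverse measure. An arc mapping monotonically onto a geodesic segment, which we call *straight*, has length at most that of the segment plus its transverse measure.

**(G2)** The surface $(Z,g)$ embeds isometrically in $\mathbb R^{2,1}$ as a convex spacelike $C^{1,1}$ surface with Gauss map $\kappa$. This identifies $T_zZ$ with $T_{\kappa(z)}\mathbb H$. Almost everywhere, $b=d\kappa$ is symmetric with eigenvalues $1$ and $t\in[0,1]$, and $g$ has curvature $-t$.

**(G3)** Let $f$ be the developing map and $\beta:\mathbb H\to\mathbb H^3$ the $1$-Lipschitz pleated map. Then $g_z$ is the pullback by $f$ of the visual metric at $\beta\kappa(z)$.

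**(G4)** If $\lambda_n\to\lambda$, there are orientation-preserving $C^1$ diffeomorphisms $Z\to Z_n$ along which the Thurston metrics and collapsing maps converge locally uniformly. Suitably normalized developing and pleated maps converge as well.

**(G5)** Every projective structure on $\mathbb D$ is a grafting, uniquely up to isometry, if we allow $\mathbb H$ to be replaced by a convex domain with geodesic boundary. Arcs ending on that boundary then have infinite measure.

When $Z$ is identified with $\mathbb D$, write $g=\rho^2|dz|^2$, and let $\rho_0\le\rho$ be the Poincaré density. Distances $d$ and balls $B(\cdot,r)$ are hyperbolic. Integrals and gradients on $Z$ refer to $g$ unless stated otherwise.

For a smooth function $\psi$ on $\mathbb H$, (G2) makes $\alpha=(\nabla\psi)\circ\kappa$ a locally Lipschitz vector field on $Z$, with
$$\nabla(\psi\circ\kappa)=b\alpha,\qquad \operatorname{div}\alpha=\operatorname{tr}(b\operatorname{Hess}\psi).\tag{2.1}$$

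**Lemma 2.1.** *If $\kappa(B(z,2))\subset B(x,D)$, then $\rho\le CD\rho_0$ on $B(z,1)$, with $C$ universal.*

*Proof.* Take $\psi=\frac12d(x,\cdot)^2$. Then $\operatorname{div}\alpha\ge1$ and $|\alpha|\le D$ on $B(z,2)$. For a cutoff $w$, integrating $\operatorname{div}(w^2\alpha)$ gives $\int w^2\le4D^2\int|\nabla w|^2$. The last integral is conformally invariant and $\rho^2$ is subharmonic, so the mean value inequality applies. ∎

### Bounded structures

Call $\Phi$ *bounded* if $\Phi/\rho_0^2$ is bounded.

**Lemma 2.2.** *The graftings of $\mathbb H$ along bounded laminations are exactly the projective structures on $\mathbb D$ with bounded Schwarzian. A bound on any one of $\|\lambda\|$, $\sup\rho/\rho_0$ and $\sup|\Phi|/\rho_0^2$ bounds the others, and makes $\kappa$ a Lipschitz quasi-isometry with controlled constants.*

*Proof.* By the theorems of Nehari, Kraus and Koebe, bounds on $\rho/\rho_0$ and on $|\Phi|/\rho_0^2$ are equivalent, also locally.

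Suppose $\|\lambda\|\le N$. By (G1), $\kappa$ is a quasi-isometry for $g$. Applying (2.1) to a Busemann function gives $\int t|\phi|\le\int|\nabla\phi|$ for compactly supported $\phi$. Every $g$-ball of a suitable radius $R(N)$ contains the preimage of a unit disk, so $t$ has integral at least $1$ over it. These balls are uniformly bi-Lipschitz to Euclidean balls. The Poincaré inequality on them therefore gives $\int|\phi|\le C\int|\nabla\phi|$.

Uniformize $Z$ by $\{|z|<r_0\}$, where $r_0\le\infty$. The area $A(r)$ and perimeter $L(r)$ of $\{|z|<r\}$ satisfy $A^2\le C^2L^2\le2\pi C^2rA'$. Hence $r_0<\infty$ and $A(r_0/2)\le C'$. Taking $r_0=1$, subharmonicity bounds $\rho(0)$. The center was arbitrary, so $\rho/\rho_0$ is bounded.

For the converse we prove a local statement.

$(*)$ *For each $M$ there is $L$ such that, if $\rho\le M\rho_0$ on $B(z,L)$, then every straight arc from $z$ over a segment of length at most $1$ has length at most $L$.*

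Suppose an initial subarc has measure $nA$. Divide it into $n$ pieces of measure $A$. One piece lies over a segment of length at most $1/n$. Its extreme leaves do not cross, so for $n=n(A)$ large they stay within distance $1$ of each other in $\mathbb H$ along a length $A$. The corresponding quadrilateral in $Z$ has area at least $A(A-2)$ and perimeter at most $4A+4$, and it lies within bounded distance of $z$. For large $A$ this contradicts the inequality $\text{area}\le M^2\cdot\text{perimeter}$, which follows from the hyperbolic isoperimetric inequality.

Now $(*)$ rules out a boundary in (G5) and bounds $\|\lambda\|$. ∎

Thus a bounded $\lambda$ realizes a quasisymmetric map $h_\lambda$, which we normalize to fix $1,i,-1$.

### Compactness

**Lemma 2.3.** *Let $\kappa_n:\mathbb D\to\mathbb H$ be collapsing maps for laminations $\lambda_n$, converging locally uniformly to $\kappa:\mathbb D\to\mathbb H$. Suppose they are uniformly proper, meaning that $\bigcup_n\kappa_n^{-1}(K)$ is relatively compact for each compact $K$. Then a subsequence of $\lambda_n$ converges to a lamination with collapsing map $\kappa$, and the Schwarzians converge to its Schwarzian.*

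*Proof.* Lemma 2.1 bounds the area of $\kappa_n^{-1}(K)$, so by (G1) the measures $\lambda_n$ are locally bounded. Pass to a limit $\lambda$. The maps $\mathrm{Gr}_\lambda\mathbb H\to\mathbb D$ of (G4) have dilatation tending to $1$ locally. By uniform properness, they send each compact set into a fixed compact set. They subconverge to an injective or constant holomorphic map $\iota$ with $\kappa\iota=\kappa_\lambda$. Since $\kappa_\lambda$ is proper, so is $\iota$, and $\iota$ is biholomorphic. Convergence of the developing maps gives the last claim. ∎

**Corollary 2.4.**

1. *If $\lambda_n\to\lambda$ and $\sup\|\lambda_n\|<\infty$, then $h_{\lambda_n}\to h_\lambda$ and $\Phi_n\to\Phi$.*
2. *Suppose $\Phi_n\to\Phi$ locally uniformly, and each of these Schwarzians is bounded. Then, after composing with isometries, $\kappa_n\to\kappa$ locally uniformly. If the bounds are uniform, the convergence is uniform on $\overline{\mathbb D}$ in the Euclidean metric.*

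*Proof.* Normalized Lipschitz quasi-isometries with fixed constants are uniformly proper and equicontinuous on $\overline{\mathbb D}$. With Lemma 2.3 this gives (1).

For (2), normalize $\kappa_n(0)=0$. There is an $M$ such that, on any compact set, $\rho_n\le M\rho_0$ for large $n$. So the $\kappa_n$ are locally equicontinuous, and they are uniformly proper by $(*)$. Lemma 2.3 and (G5) identify every limit with $\kappa$ up to isometry. The last assertion follows from equicontinuity. ∎

## 3. Growth and boundedness

**Theorem 3.1.** *Suppose $\lambda$ realizes a map $h$ with a $K$-quasiconformal extension, and $|\Phi|=O((1-|z|)^{-2-2q})$ with $0<q<1$. Then $\|\lambda\|\le C(K,q)$.*

*Proof.* By Nehari's theorem, $f$ is univalent on the Euclidean disk of radius $c(1-|z|)^{1+q}$ about $z$. Koebe's theorem gives $\rho=O((1-|z|)^{-1-q})$, so $d(0,\kappa z)=O(e^{q\,d(0,z)})$.

Let $Q$ be a $K$-quasiconformal extension of $h^{-1}$. It is a quasi-isometry with controlled constants. It suffices to bound $d(\kappa z,Qz)$ in terms of $K$ and $q$, since Lemmas 2.1 and 2.2 then apply.

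Fix $q<q_1<q_2<1$ and a point $z_0$. The function $d(\kappa z,Qz)e^{-q_1d(z_0,z)}$ attains its maximum. Normalize so that this happens at $0$ and $Q(0)=0$. With $D=d(\kappa(0),0)$ we have
$$d(\kappa z_0,Qz_0)\le D,\qquad d(\kappa z,Qz)\le De^{q_1d(0,z)}.\tag{3.1}$$
We must bound $D$, so assume it is large.

Let $H$ be the half-plane of points at least as close to $0$ as to $\kappa(0)$. Put $u=(d(\kappa(\cdot),H)-1)_+$. On $\{u>0\}$, use (2.1) with $\psi=d(\cdot,H)$. Let $m$ be the component of $\alpha$ orthogonal to a unit eigenvector of $b$ with eigenvalue $1$. Then
$$\langle\alpha,\nabla u\rangle\ge|\nabla u|^2,\qquad|\alpha-\nabla u|\le|m|,\qquad\operatorname{div}\alpha\ge m^2\tanh1\ge m^2/2 .$$
Integrate $\operatorname{div}(w^2u\alpha)$ and use $2w|\nabla w||m|\le\frac12w^2m^2+2|\nabla w|^2$. Whenever $wu$ has compact support, this gives the conformally invariant inequality
$$I:=\int|\nabla(wu)|^2\le\int|\nabla w|^2(u^2+2u).\tag{3.2}$$

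The Euclidean diameter of $Q^{-1}(\mathbb H\setminus H)$ tends to $0$ as $D\to\infty$, at a rate depending only on $K$. Map $\mathbb D$ to the strip $0<y<\pi$, with $0\mapsto i\pi/2$, so that this set lies in $\{x>L+1\}$, where $L\to\infty$ as $D\to\infty$. From here on use the Euclidean metric of the strip. On $\{|x|\le L\}$ the function $u$ vanishes near the horizontal sides, and (3.1) gives
$$u\le CDe^{q_1|x|}/\sin y .$$

Take $w=e^{-q_2|x|}\chi^2$, with $\chi=\min(1,(L-|x|)_+)$. The inequalities of Wirtinger and Hardy give $\int(wu)^2\le I$ and $\int(wu)^2/\sin^2y\le CI$.

On $\{|x|\le L-1\}$, the right integrand in (3.2) is at most $q_2(wu)^2+Cw^2$. On the remainder it is at most $Ce^{-2q_2|x|}\chi^2(u^2+1)$. There we use
$$\chi^2\le\delta\chi^4/\sin^2y+\delta^{-1}\sin^2y .$$
For small $\delta$ the multiples of $I$ can be absorbed, leaving
$$\int(wu)^2\le C+Ce^{-2(q_2-q_1)L}D^2.$$

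By (3.1) and Lemma 2.1, $\kappa$ is $CD$-Lipschitz near $i\pi/2$, where $u=D/2-1$. So the left side is at least $cD^2$. This bounds $D$. ∎

**Example 3.2.** In the upper half-plane, take the vertical geodesics with transverse measure $c\,dx$, where $c>0$. The Thurston metric is
$$(c+1/y)^2dx^2+dy^2/y^2=(c+1/y)^2(dx^2+d\eta^2),\qquad \eta=c^{-1}\log(1+cy).$$
Thus $\kappa(x+i\eta)=x+i(e^{c\eta}-1)/c$, and the lamination realizes the identity. Its Schwarzian is translation invariant, hence constant. In the disk it is therefore $O((1-|z|)^{-4})$. This example is modeled on the harmonic maps of Li–Tam [LT].

## 4. Infinitesimal grafting

In this section $\lambda$ is the lift of a weighted multicurve on a closed surface, and $\|\lambda\|\le N$. Constants $C$ depend only on $N$.

The surface $Z=\mathbb D$ consists of a hyperbolic part $P$ and a union $F$ of flat strips. On each strip choose oriented isometric coordinates $(s,y)$, with $s$ along the leaves. Let $J$ be rotation by $\pi/2$.

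### A linear system

Consider pairs $u=(\theta,a)$ of real functions, with $\theta$ defined on $Z$ and $a$ on $F$. Put
$$|u|^2=|\nabla\theta|^2+\theta^2+1_F(a^2+a_s^2),$$
and let $\mathcal H$ be the Hilbert space of pairs with $\int|u|^2<\infty$. Define
$$\mathcal B(u,u')=\int\big(\langle\nabla\theta,\nabla\theta'\rangle+(1+1_P)\theta\theta'\big)+\int_F(a_sa'_s+\theta_ya'-a\theta'_y).$$
A *source of size $\sigma$* is a functional that integrates $(\nabla\theta',\theta',1_Fa',1_Fa'_s)$ against a coefficient vector of pointwise length at most $\sigma$.

**Proposition 4.1.** *Let $\mathcal L$ be a source of compactly supported size $\sigma\in L^2$. There is a unique $u\in\mathcal H$ with $\mathcal B(u,\cdot)=\mathcal L$. For every positive harmonic function $\omega$ on $\mathbb D$,*
$$\int\omega|u|^2\le C\int\omega\sigma^2 .$$

*Proof.* Replacing $\omega(z)$ by $\omega(rz)$ and letting $r\to1$, we may assume $\omega$ is bounded above and below. Write $\|\cdot\|$ for the norm of $L^2(\omega)$.

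A Poisson kernel on $\mathbb H$ satisfies $|\nabla\omega|=\omega$, and its Hessian has eigenvalues $\pm\omega$. Also $\rho\ge\rho_0$, and each component of $P$ lies isometrically in a round disk. The Herglotz representation therefore gives
$$|\nabla\omega|\le\omega\ \text{ on }Z,\qquad|\operatorname{Hess}\omega(V,V)|\le\omega|V|^2\ \text{ on }P.\tag{4.1}$$

*Step 1: a Poincaré inequality.* Call $u$ *balanced* if $\mathcal B(u,(\theta',0))=0$ for all $\theta'$. We claim that then
$$\|a\|\le C(\|\nabla\theta\|+\|\theta\|+\|a_s\|).\tag{4.2}$$

Let $\chi$ be the pullback by $\kappa$ of a cutoff equal to $1$ on $B(x,2)$ and supported in $B(x,3)$. Put $\bar a(y)=\int\chi a\,ds$ on each strip. Let $\Theta$ be continuous, constant on components of $P$, and zero at a point over $x$, with $\Theta_s=0$ and $\Theta_y=\bar a$ on $F$. Then $\chi\Theta$ has $H^1$ norm at most $C(\int\bar a^2dy)^{1/2}$, where the integral runs over all strips.

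Since $\chi_y=0$ on $F$, testing with $\theta'=\chi\Theta$ gives
$$\int\bar a^2dy\le C\int_{\kappa^{-1}B(x,3)}(|\nabla\theta|^2+\theta^2).$$
Apply the one-dimensional Poincaré inequality on the leaves meeting $B(x,1)$, and sum over a net of points $x$ using (4.1). This proves (4.2).

*Step 2: existence and reduction.* Solve $\mathcal B((\theta_0,0),(\theta',0))=\mathcal L(\theta',0)$ for $\theta_0$. Testing with $\omega\theta_0$ and using harmonicity gives $\|(\theta_0,0)\|\le C\|\sigma\|$.

The space $\mathcal H$ is the direct sum of $\{a=0\}$ and the balanced pairs. By (4.2) with $\omega=1$, the form $\mathcal B$ is coercive on the balanced pairs. Existence and uniqueness follow from the Lax–Milgram theorem.

Subtracting $(\theta_0,0)$, we may assume that $u$ is balanced and that $\mathcal L(u')=\int_F(\phi_0a'+\phi_1a'_s)$, with $\|\phi_i\|\le C\|\sigma\|$. By density, take the $\phi_i$ smooth and compactly supported in the open strips.

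Let $\psi$ be the decaying solution of $\psi_{ss}-\psi=\phi_0-\partial_s\phi_1$. The kernel of this equation is $-\frac12e^{-|s-s'|}$ and $|\partial_s\log\omega^{1/2}|\le\frac12$. Hence $\|\psi\|+\|\psi_s\|\le C\|\sigma\|$.

Put $A=a+\psi$. The equations become $\Delta\theta=2\theta$ on $P$, and
$$\Delta\theta-\theta=a_y,\qquad A_{ss}=\theta_y+\psi\quad\text{on }F.$$
It follows that $(\partial_s^2-1)(A_y+\theta)=0$. Taking the Fourier transform in $s$ gives
$$A_y=-\theta,\qquad\text{and so}\qquad\Delta A=\psi .$$
On $\partial P$ the transmission condition is $\theta_y|_P=\theta_y|_F-a=A_{ss}-A$. Elliptic regularity for transmission problems shows inductively that $A$ and $\theta$ lie in every Sobolev space $H^k$ on the respective sides. The geometry is periodic, so this holds globally and justifies the integrations below.

*Step 3: the weighted identity.* Put $v=A_s$ on $F$, and extend $v$ to $P$ by solving $\Delta v=2v$ with these boundary values. Let $V=\nabla v+J\nabla\theta$. On $F$ we have $V=\psi\,\partial_s$. On $P$ we have $\operatorname{div}V=2v$ and $\operatorname{curl}V=2\theta$, and Bochner's formula gives
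$$\tfrac12\Delta|V|^2=|\nabla V|^2+|V|^2\ge2(v^2+\theta^2)+|V|^2 .$$

Define the vector field
$$\mathcal F=\begin{cases}\frac12\omega\nabla|V|^2+\langle\nabla\omega,V\rangle V-|V|^2\nabla\omega&\text{on }P,\\ \omega\nabla(A^2)-A^2\nabla\omega&\text{on }F.\end{cases}$$
Along $\partial P$, the transmission condition gives $V|_P=A\partial_s+n\partial_y$ for some function $n$. The formulas for the divergence and curl then give $\frac12\partial_y|V|^2=(An)_s-2A\theta$. So the normal component of $\mathcal F$ on the side of $P$ is
$$(\omega An)_s-2\omega A\theta-A^2\omega_y .$$
On the side of $F$ it is the same without the first term, which integrates to zero along each boundary line. Hence $\int_P\operatorname{div}\mathcal F+\int_F\operatorname{div}\mathcal F=0$.

On $F$ we have $\operatorname{div}\mathcal F=2\omega(v^2+\theta^2)+2\omega A\psi$. On $P$, using $\nabla_VV=\frac12\nabla|V|^2+2\theta JV$ and (4.1),
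$$\begin{aligned}\operatorname{div}\mathcal F&=\tfrac12\omega\Delta|V|^2+\operatorname{Hess}\omega(V,V)+2\langle\nabla\omega,(v+\theta J)V\rangle\\&\ge2\omega(v^2+\theta^2)+2\langle\nabla\omega,(v+\theta J)V\rangle .\end{aligned}$$
The last term has integral zero over the whole of $Z$, because $\omega$ is harmonic and
$$2(v+\theta J)V=\nabla(v^2-\theta^2)+2J\nabla(v\theta).$$
Its integral over $P$ is thus minus its integral over $F$, where $|V|=|\psi|$. We conclude that
$$\|v\|^2+\|\theta\|^2\le\int_F\omega|\psi|(|A|+|v|+|\theta|)\le C\|\sigma\|(\|u\|+\|\sigma\|).\tag{4.3}$$

*Step 4: conclusion.* Direct computation gives
$$\mathcal B(u,\omega u)=\int\omega\big(|\nabla\theta|^2+(1+1_P)\theta^2\big)+\int_F(\omega a_s^2+\omega_saa_s-\omega_ya\theta).$$
With (4.1) and (4.2), this yields $\|u\|\le C(\|\sigma\|+\|a_s\|+\|\theta\|)$. Since $a_s=v-\psi_s$, inequality (4.3) finishes the proof. ∎

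**Corollary 4.2.** *Suppose $E(z)=\int_{B(z,1)}|u|^2$ is bounded, and $\mathcal B(u,\cdot)$ agrees on compactly supported pairs with a source of bounded size $\sigma$. Then for some $\epsilon=\epsilon(N)>0$,*
$$E(z)\le C\sup_{z'}e^{-\epsilon d(z,z')}\sigma(z')^2 .$$

*Proof.* Take $z=0$. Let $\chi$ equal $1$ on $B(0,R)$ and vanish outside $B(0,2R)$, with $|\nabla\chi|\le1/R$. Then $\chi u$ has a source of size $C(\chi\sigma+|\nabla\chi||u|)$.

Split this source between the half-disks $\pm\operatorname{Re}z>0$. Apply Proposition 4.1 to each part with $\omega=(1-|z|^2)/|1\pm z|^2$, which is at most $1-|z|^2$ on that half. The integral of $1-|z|^2$ over each annulus of hyperbolic width $1$ about $0$ is at most $C$. Hence
$$E(0)\le\frac CR\sup_{B(0,2R)}E+CR\sup_{B(0,2R)}\sigma^2 .$$
Fix $R\ge2C$ and iterate. ∎

### Changing the weights

Let $\dot\lambda$ be an invariant infinitesimal change $\dot w$ of the weights $w>0$, and let $\dot Y$ be the resulting variation of $\mathrm{gr}_\lambda X$. Stretching the strips shows that $\dot Y$ is represented by the Beltrami coefficient $-\frac c21_F$, where $c=\dot w/w$.

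**Proposition 4.3.** *Let $\nu$ be the harmonic Beltrami differential representing $\dot Y$, and put $\sigma=|\nu|+|\nabla\nu|$, measured in the Poincaré metric. Then for some $\epsilon=\epsilon(N)>0$,*
$$|\langle e(\dot\lambda),\varphi\rangle|\le C\int_{\mathbb H}|\varphi(x)|\,\sup_ze^{-\epsilon d(x,\kappa z)}\sigma(z).\tag{4.4}$$
*In the other direction, $\|\dot Y\|\le3\|e(\dot\lambda)\|$ in the Teichmüller norm.*

*Proof.* There is a continuous invariant vector field $H_1$ with $\bar\partial H_1=\nu+\frac c21_F$. Put $H=H_1$ on $P$ and $H=H_1+icy$ on $F$. Then $\bar\partial H=\nu$ on both parts. Near a boundary line, $H$ becomes smooth after subtracting an imaginary constant on the flat side. Therefore $v+i\theta=\rho^{-2}\partial(\rho^2H)$ is Lipschitz. Differentiating it gives
$$\nabla v+J\nabla\theta=1_PH+\gamma,\qquad\gamma=2\rho^{-4}\partial(\rho^2\nu).\tag{4.5}$$
The function $\log(\rho/\rho_0)$ and its Laplacian are bounded, so its gradient is bounded and $|\gamma|\le C\sigma$.

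On $F$ put $a=\operatorname{Re}H$, so that $a_s=v+\operatorname{Re}\nu$ and $a_y=-\theta+\operatorname{Im}\nu$. The field equal to $H$ on $P$ and to $a\partial_s$ on $F$ has continuous tangential component. Its distributional curl is thus $(1+1_P)\theta-1_F\operatorname{Im}\nu$.

Pair (4.5) with $J\nabla\theta'$ and, on $F$, with $a'\partial_s$. This shows that $u=(\theta,a)$ has a source of size $C\sigma$. The function $E$ is bounded by periodicity, so Corollary 4.2 applies.

Push $H_1|_P$ forward by $\kappa$. The result is a bounded vector field on $\mathbb H$ whose jump across a leaf is $i\int_0^w(v+i\theta-\nu)\,dy-i\dot w$. Its distributional $\bar\partial$ annihilates $\varphi$, which says that
$$\langle e(\dot\lambda),\varphi\rangle=\int_P\nu\,\kappa^*\varphi-\frac12\int_F(v+i\theta-\nu)\,\varphi(\kappa_*\partial_s,\kappa_*\partial_s).$$
Corollary 4.2 and the mean value inequality for $\varphi$ now give (4.4).

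For the last claim, let $\mu$ be the harmonic Beltrami differential on $\mathbb H$ representing $e(\dot\lambda)$. The Bergman reproducing formula gives $\|\mu\|_\infty\le3\|e(\dot\lambda)\|$. There is an invariant field $W$ with $\bar\partial W=\mu$ off the leaves and jump $-i\dot w$ across them.

Define $v+i\theta$ from $W$ as above, now using the hyperbolic metric. It is again continuous. Since $\mu$ is harmonic, (4.5) becomes $W=\nabla v+J\nabla\theta$. Taking the curl gives $\Delta\theta=2\theta$ on a closed surface, so $\theta=0$. Along a leaf, $W_s=v+\mu$ and $v_{ss}=v+\operatorname{Re}\mu$. Hence $|W_s|\le2\|\mu\|_\infty$.

Extend $W$ from $P$ continuously over each strip by $W(s,0^-)-icy$. The $\bar\partial$ of this field shows that $\dot Y$ is represented by $\mu1_P+\frac12W_s1_F$, whose norm is at most $\|\mu\|_\infty$. ∎

## 5. Reflection groups and uniqueness

We use the infinitesimal earthquake theorem: $e$ is a bijection from bounded laminations to the tangent space of universal Teichmüller space, and $\|e(\lambda)\|$ is comparable to $\|\lambda\|$ [Ga, Hu, MS]. The mean value inequality shows that $e$ is weak-$*$ continuous on each set $\{\|\lambda\|\le N\}$.

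### Approximation

For $n\ge5$, let $\Pi_n$ be the regular right-angled $n$-gon centered at $0$, and let $\Gamma_n$ be its reflection group. These polygons exhaust $\mathbb H$. Their sides have length less than $2$, and nonadjacent sides are more than $1$ apart.

A leaf of a $\Gamma_n$-invariant lamination cannot cross its mirror image. If it meets $\Pi_n$, it therefore contains a side or a common perpendicular of two sides. So the invariant laminations form finitely many cones, each given by positive weights on a fixed multicurve in a closed surface cover.

**Lemma 5.1.** *Every bounded $\lambda$ is a limit of $\Gamma_n$-invariant laminations $\lambda^n$ with $\|\lambda^n\|\le C\|\lambda\|$.*

*Proof.* Partition $\partial\Pi_n$ into half-open sides. For sides $i,j$ at cyclic distance at least $3$, give their common perpendicular the total mass of the leaves joining them. The pairs that occur are not interlaced, so these perpendiculars are disjoint. Extend by reflection.

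Each chord has moved by at most $2$, and a ball of radius $\frac12$ meets at most four tiles. This gives the bound. A chord meeting a fixed compact set has endpoints tending to infinity, so its displacement on compact sets tends to zero. ∎

A $\Gamma_n$-invariant Beltrami coefficient $\mu$ determines a point in the Teichmüller space of a closed normal cover. The Dumas–Wolf theorem provides a lamination $\lambda(\mu)$ realizing it, which is $\Gamma_n$-invariant by uniqueness. If $\|\mu\|_\infty\le k<1$, then $\|\lambda(\mu)\|\le N(k)$ by Theorem 3.1.

**Lemma 5.2.** *Let $\mu_0^n,\mu_1^n$ be $\Gamma_n$-invariant, with norms at most $k<1$, and put $e_n=e(\lambda(\mu_1^n))-e(\lambda(\mu_0^n))$. Then*
$$\|e_n\|\le C(k)\|\mu_1^n-\mu_0^n\|_\infty .$$
*If $\mu_1^n-\mu_0^n\to0$ locally uniformly, then $e_n\to0$ weak-$*$.*

*Proof.* Interpolate linearly by $\mu_t^n$, and put $\lambda_t=\lambda(\mu_t^n)$. By [DW] this path is continuous, and grafting is an immersion on each open cone. It is smooth there, since the stretching of strips depends smoothly on the weights.

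Partition $[0,1]$ into finitely many Borel sets $T$ according to the cone containing $\lambda_t$. At each nonisolated point of $T$, the path has a derivative relative to $T$, and (4.4) applies to it.

Fix $\varphi$. Let $M_n$ be the supremum over $t$ of the right side of (4.4), and put $G(t)=\operatorname{Re}\langle e(\lambda_t),\varphi\rangle$. The derivative of $G$ relative to $T$ is bounded by $M_n$, so $G(T)$ has measure at most $M_n|T|$. Since $G([0,1])$ is an interval, $|G(1)-G(0)|\le M_n$.

The vector $\dot Y_t$ is represented by a coefficient of modulus $|\mu_1^n-\mu_0^n|/(1-|\mu_t^n|^2)$, transported by a normalized quasiconformal map of bounded dilatation. Its harmonic representative is its Bergman projection. Hence $\sigma\le C\|\mu_1^n-\mu_0^n\|_\infty$, which gives the first claim. Under the second hypothesis, $\sigma\to0$ locally uniformly and uniformly in $t$. Then $M_n\to0$ by dominated convergence. ∎

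*Proof of Theorem 1.2.* Let $\mu$ be the Beltrami coefficient of a quasiconformal extension of $h$. Let $\mu^n$ be its *periodization*, the $\Gamma_n$-invariant coefficient equal to $\mu$ on $\Pi_n$. The laminations $\lambda(\mu^n)$ are uniformly bounded. By Corollary 2.4, any limit realizes $h$.

Suppose $\lambda_0,\lambda_1$ both realize $h$ and satisfy the growth condition. They are bounded by Theorem 3.1. Approximate them by Lemma 5.1, and let $\mu_i^n$ be the Beltrami coefficient of the Douady–Earle extension of $h_{\lambda_i^n}$. By [DE] and Corollary 2.4, these coefficients are invariant, have norms at most some $k<1$, and have the same locally uniform limit. Lemma 5.2 gives $e(\lambda_0)=e(\lambda_1)$, so $\lambda_0=\lambda_1$.

Uniqueness implies $\Gamma$-invariance. Example 3.2 gives the failure at $p=4$. ∎

*Proof of Theorem 1.3.* For the second inequality, represent the two graftings by coefficients of norm at most $\tanh3R$ whose difference has norm at most twice their distance. Periodize, apply Lemma 5.2, and pass to the limit.

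For the first inequality, represent $e(\lambda)$ and $e(\lambda')$ by Beltrami differentials whose difference has norm $\|e(\lambda)-e(\lambda')\|$. Periodize them and apply $e^{-1}$. This gives uniformly bounded $\Gamma_n$-invariant laminations converging to $\lambda$ and $\lambda'$. Since $e$ is linear on each cone, the segment between the two vectors pulls back to a piecewise linear path. Integrate the last estimate of Proposition 4.3 along it, and use the lower semicontinuity of $d_T$. ∎

## 6. Proof of the main theorem

Let $\Gamma$ be finitely generated. If $X$ has finite area, every compatible $h$ is quasisymmetric and Theorem 1.2 applies. So assume the area is infinite.

Put $\Gamma'=h\Gamma h^{-1}$, $Y=\mathbb D/\Gamma'$ and $k^*=h^{-1}$. Let $\varrho:\Gamma'\to\Gamma$ be the induced isomorphism. Let $\Omega\subset\partial\mathbb D$ be the domain of discontinuity of $\Gamma'$. It is open and dense, and its quotient is the compact border of $Y$.

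Let $Q(Y)$ be the space of bounded $\Gamma'$-invariant Schwarzians. By (G5), the collapsing map of $\Phi\in Q(Y)$ is equivariant for a Fuchsian representation of $\Gamma'$. Write $p(\Phi)$ for its conjugacy class. This is a point of the reduced Teichmüller space of $X$, which is a finite-dimensional manifold. By Corollary 2.4, $p$ is continuous for locally uniform convergence.

For maps of $\overline{\mathbb D}$, let $\|\cdot\|_\infty$ denote Euclidean uniform distance. For circle homeomorphisms we use the uniform distance between lifts to $\mathbb R$. Two $\varrho$-equivariant homeomorphisms agree on the limit set, and we choose their lifts to agree there too.

### Short arcs

**Lemma 6.1.** *For any arc $c$ in $Z$, the Euclidean length of $\kappa\circ c$ is at most twice the length of $f\circ c$ in the visual metric at $\beta(0)$.*

*Proof.* Put $r=d(0,\kappa z)$. The visual metrics at $\beta(0)$ and $\beta\kappa(z)$ differ by a factor of at most $e^r$. At $\kappa(z)$, the Euclidean metric is at most $2e^{-r}$ times the hyperbolic one. Now use (G3) and the fact that $\kappa$ is $1$-Lipschitz. ∎

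### Moving the boundary values

We use the Mergelyan–Bishop theorem [BiE]. Let $K$ be a compact subset of an open Riemann surface whose complement has no relatively compact component. Then every function continuous on $K$ and holomorphic in its interior is a uniform limit of functions holomorphic on the surface.

**Proposition 6.2.** *Let $\Phi\in Q(Y)$ have a $\varrho$-equivariant collapsing map $\kappa$ with boundary values $k$. Given $\delta>0$ and $r<1$, there is $\Phi'\in Q(Y)$, with a $\varrho$-equivariant collapsing map $\kappa'$ and boundary values $k'$, such that:*

1. *$\|k'-k^*\|_\infty<\delta$;*
2. *$\|\kappa'-\kappa\|_\infty<\|k-k^*\|_\infty+\delta$;*
3. *$|\Phi'-\Phi|<\delta$ and $d(\kappa',\kappa)<\delta$ on $\{|z|\le r\}$.*

*Proof. Step 1: a family.* Let $B$ be a small closed coordinate ball about $X$ in reduced Teichmüller space, of radius $r_B$. Choose quasiconformal deformations $F_\tau$ of $\Gamma$ representing $\tau\in B$, continuous in $\tau$ and equal to the identity at the center.

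Theorem 1.2 gives $\Phi_\tau\in Q(Y)$ whose collapsing map has boundary values $F_\tau k$. Thus $p(\Phi_\tau)=\tau$. The family is uniformly bounded by Theorem 3.1. It is continuous, and equals $\Phi$ at the center, by Corollary 2.4 and uniqueness.

Replace $\Phi_\tau$ by the truncated Bergman integral
$$\frac3\pi\int_U\frac{(1-|\zeta|^2)^2\,\Phi_\tau(\zeta)}{(1-z\bar\zeta)^4}\,|d\zeta|^2,$$
where $U$ is the preimage of a large compact subset of $Y$. The new family is invariant and uniformly bounded. It is holomorphic across $\Omega$, continuously in $\tau$. As $U$ grows, it converges locally uniformly to the old family, uniformly in $\tau$.

Choose first $B$ small and then $U$ large. By Corollary 2.4 we can arrange that $|p(\Phi_\tau)-\tau|<r_B/2$ for all $\tau$. We can also make every $\Phi_\tau$ as close as we wish to $\Phi$ on compact sets, and every $\kappa_\tau$ as close as we wish to $\kappa$ on $\overline{\mathbb D}$.

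*Step 2: arcs.* The homeomorphism $\psi=k^{-1}k^*$ commutes with $\Gamma'$ and preserves each component of $\Omega$. Identify the preimage of a collar of the border with $\Omega\times[0,1]$, with the border at level $0$ and an invariant length coordinate on $\Omega$.

Choose increasing invariant sets $E_j\subset\Omega$, finite modulo $\Gamma'$ and with dense union. For $\eta\in E_j$, let $c_\eta$ be the straight segment from $(\psi(\eta),1/j)$ to $(\eta,0)$. When $\Omega$ is the whole circle, use the chosen lift of $\psi$ to draw it. These segments are disjoint because $\psi$ is monotone.

Keep $\Phi_\tau$ outside $\Omega\times[0,1/j)$, and redefine it on each segment $c:[0,1]\to\overline{\mathbb D}$ by
$$\Phi^\sharp_\tau(c)\,c'^2=S(f_\tau\circ c\circ\alpha)-S(c).$$
Here $S$ is the Schwarzian in the real parameter, and $\alpha$ is a diffeomorphism of $[0,1]$ onto a very short initial interval, equal to the identity near $0$. The data $\Phi^\sharp_\tau$ are continuous and invariant. Along $c$ they develop to the curve $f_\tau\circ c\circ\alpha$, which is as short as we wish.

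Fill in the punctures of $Y$ and enlarge it slightly across its border. On this open surface, the line bundle of quadratic differentials with at most simple poles at the punctures is trivial. So the Mergelyan–Bishop theorem approximates $\Phi^\sharp_\tau$ by elements $\Phi_{j,\tau}\in Q(Y)$. A partition of unity on $B$ makes them continuous in $\tau$.

Normalize all developing maps by their $2$-jets at $0$. Choose $\alpha$ and the approximation error at stage $j$ so that the following hold as $j\to\infty$, uniformly in $\tau$:

- $\Phi_{j,\tau}\to\Phi_\tau$ locally uniformly.
- For each fixed $\eta\in\bigcup E_j$, the spherical length of $f_{j,\tau}\circ c_\eta$ tends to $0$.
- For each such $\eta$, the $C^1$ distance from $f_{j,\tau}$ to $f_\tau$ along $\{\psi(\eta)\}\times[1/j,1]$ tends to $0$.

This is possible by continuous dependence in the Schwarzian differential equation, imposing the conditions for finitely many $\eta$ at each stage.

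*Step 3: restoring $X$.* For large $j$ we have $|p(\Phi_{j,\tau})-\tau|<r_B$ on $B$. Brouwer's theorem gives $\tau_j$ with $p(\Phi_{j,\tau_j})=X$. Pass to a subsequence with $\tau_j\to\tau$.

Write $\kappa_j$ and $k_j$ for the collapsing map of $\Phi_{j,\tau_j}$ and its boundary values. By Corollary 2.4 we may normalize so that $\kappa_j\to\kappa_\tau$ locally uniformly. The points $\beta_j(0)$ stay bounded, by Lemma 2.3 and (G4).

*Step 4: control near the circle.* We claim that
$$k_j\to k_\tau\psi\ \text{ uniformly},\qquad\limsup_j\|\kappa_j-\kappa_\tau\|_\infty\le\|k_\tau\psi-k_\tau\|_\infty.\tag{6.1}$$

Fix a small $\epsilon>0$. Choose cyclically ordered points $\eta_1,\dots,\eta_m\in\bigcup E_j$ so that the points $\zeta_i=k_\tau\psi(\eta_i)$ divide the circle into arcs shorter than $\epsilon$.

For $r'$ near $1$ and $j$ large, let $\gamma_i$ run from the circle $|z|=r'$ along $\{\psi(\eta_i)\}\times[1/j,1]$ to level $1/j$, and then along $c_{\eta_i}$. These paths cut $\{r'\le|z|\le1\}$ into regions $R_i$. Each $R_i$ is separated from $0$ by a crosscut made of $\gamma_i$, $\gamma_{i+1}$ and an arc of $|z|=r'$.

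Let $U_i$ be the closed Euclidean disk of radius $2\epsilon$ about $\zeta_i$. If $r'$ is close enough to $1$ and then $j$ is large enough, $\kappa_j$ maps this crosscut into $U_i$. On the circular arc this follows from $\kappa_j\to\kappa_\tau$. On $\gamma_i$ and $\gamma_{i+1}$ it follows from Step 2 and Lemma 6.1.

The set $\mathbb H\setminus U_i$ is connected. Since $\kappa_j$ is proper and onto with connected fibers, its preimage is connected too. That preimage contains $0$ and misses the crosscut, so it misses $R_i$. Hence $\kappa_j(R_i)\subset U_i$, which proves the first part of (6.1).

The region $R_i$ lies near the boundary arc spanned by $\eta_i,\eta_{i+1},\psi(\eta_i),\psi(\eta_{i+1})$. So $\kappa_\tau(R_i)$ is within $\|k_\tau\psi-k_\tau\|_\infty+2\epsilon$ of $\zeta_i$. This proves the second part.

Finally, the representation of $\kappa_j$ is conjugate to $\varrho$, and it is as close to $\varrho$ as we wish. Its conjugacy class is locally closed, so the conjugating isometry can be taken close to the identity. Compose $\kappa_j$ with this isometry. Since $\kappa_\tau$ is close to $\kappa$ and $k\psi=k^*$, statements (1)–(3) hold for large $j$. ∎

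*Proof of Theorem 1.1.* Since $X$ has finite topological type, there is a quasisymmetric $\varrho$-equivariant circle homeomorphism. Theorem 1.2 then provides $\Phi_0\in Q(Y)$ with a $\varrho$-equivariant collapsing map.

Apply Proposition 6.2 repeatedly, with errors $2^{-n}\delta$ and radii $r_n\uparrow1$. We obtain $\Phi_n$ and $\kappa_n$ with $k_n\to k^*$. By (1) and (2), the $\kappa_n$ converge uniformly on $\overline{\mathbb D}$ to a continuous map $\kappa$ with boundary values $k^*$. In particular they are uniformly proper. By (3), $\kappa(\mathbb D)\subset\mathbb H$ and the $\Phi_n$ converge locally uniformly.

By Lemma 2.3, $\kappa$ is the collapsing map of a limit $\lambda$ of $\Gamma$-invariant laminations. Thus $\lambda$ is $\Gamma$-invariant and realizes $h$.

Its Schwarzian is within $\delta$ of $\Phi_0$ on $\{|z|\le r_1\}$, and $\delta$ and $r_1$ were arbitrary. Varying the initial quasisymmetric map on the border gives infinitely many choices of $\Phi_0$, so infinitely many laminations realize $h$. When $\Gamma$ is trivial, $\Phi_0$ can be any polynomial, which gives density. ∎

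## 7. An obstruction in infinite type

The curvature of a grafted surface is paid for by the area of $X$. If that area grows slowly enough, it forces the conformal type of every grafting.

**Proposition 7.1.** *Suppose the balls about some point of $X$ have area $O(\log r)$ as $r\to\infty$. Then no grafting of $X$ has a Green's function.*

*Proof.* Let $K$ be the curvature of the Thurston metric. By (G1) and (G2), $\kappa$ is $1$-Lipschitz and pushes $|K|\,dA$ forward to the area of $X$. So $\int_{D_r}|K|=O(\log r)$ for the Thurston balls $D_r$ about a fixed point. This remains true after a sufficiently fine conformal smoothing of the metric.

In geodesic polar coordinates, up to the cut locus, the Jacobian $\mathcal J$ satisfies $\mathcal J''=-K\mathcal J$. Hence
$$\mathcal J(r)\le r\Big(1+\int_0^r|K|\mathcal J\Big).$$
Integrating gives $\operatorname{Area}(D_r)=O(r^2\log r)$, so $\int^\infty r\,dr/\operatorname{Area}(D_r)=\infty$. A complete surface with this property is parabolic [Gr]. ∎

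*Proof of Theorem 1.4.* Glue hyperbolic pairs of pants in a one-sided chain, the first with two cusps and each of the others with one. Make the $n$-th gluing geodesic so short that its collar has width at least $e^n$. The resulting surface $X=\mathbb H/\Gamma$ is complete and of the first kind. A ball of radius $r$ about a fixed point meets $O(\log r)$ pairs of pants, so Proposition 7.1 applies.

Let $Y$ be the unit disk minus a discrete set accumulating at every point of the circle. It is of the first kind and has a Green's function. Both surfaces are homeomorphic to a plane minus an infinite closed discrete set.

An orientation-preserving homeomorphism $X\to Y$ preserves the cyclic order of the hyperbolic fixed points, which are dense in both circles. It therefore induces a circle homeomorphism $h$ compatible with $\Gamma$. An invariant lamination realizing $h$ would make $Y$ a grafting of $X$, contradicting Proposition 7.1. ∎
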